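# Sharp convergence rates for blocked Gibbs samplers and interval shuffles via Gaussian comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst possible $L^2$ convergence rate of a Gibbs sampler, given only bounds on the maximal correlation of each pair of coordinates conditionally on the others. Let $C$ be the matrix of these bounds. If $I-C$ is positive definite, the slowest target is the Gaussian distribution with precision $I-C$. This holds simultaneously for all choices of blocks, overlapping or not, for all deterministic or random update orders, and for every number of steps. Such a comparison was previously available for uniform random scans over disjoint blocks. The result holds for arbitrary orthogonal projections, and therefore also applies to random walks on compact groups. We deduce Caputo's spectral gap conjecture on the symmetric group, and the conjecture of Alon and Puder on the unitary group, for all weighted hypergraphs whose hyperedges are intervals. We also obtain an analogue for every finite Coxeter group.

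## 1 Introduction

A Gibbs sampler keeps some coordinates of a random vector fixed and redraws the others from their conditional distribution. Its speed depends on the target distribution, on the blocks of coordinates that are redrawn together, and on the order in which the blocks are visited. The first of these is usually understood only locally, through the dependence between two coordinates when all the others are fixed. It is then natural to ask what such local information implies for a given sampler.

As a small example, place six cards in a row. Each window of consecutive positions has its own rate, at which the cards inside it are uniformly rearranged. Two adjacent swaps interact through a group with six elements, so the local dependence is easy to compute. The windows, however, overlap and have different lengths, and the chain has $720$ states. We will see that the local computation suffices to identify the spectral gap exactly, for any number of cards and any rates.

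The earliest exact results concern two coordinates or Gaussian targets. Liu, Wong and Kong (1994) showed that the two-component sampler is governed by the maximal correlation of its components. For Gaussian targets, the sampler is a noisy Gauss–Seidel iteration, and its rate can be read from a finite matrix (Amit, 1991; Roberts and Sahu, 1997). For general targets, random and deterministic scans can be compared with each other (Chlebicka, Łatuszyński and Miasojedow, 2023; Kwon, 2026), at a cost that is polynomial in the dimension.

A second line of work starts from the influence matrix of Dobrushin (1970). It controls the vector of coordinate oscillations of a function, and handles both random and deterministic scans (Hayes, 2006; Dyer, Goldberg and Jerrum, 2008). Influences are measured in total variation or by couplings, and can be large even when maximal correlations are small.

A third approach uses angles between subspaces. Kassabov (2011) bounded the distance to an intersection of subspaces in terms of their pairwise angles, and obtained the spectral gap of a finite Coxeter group for its standard generators. Leake and Oveis Gharan (2025) bounded the gap of the single-site random scan in terms of pairwise conditional correlations. The result closest to ours is due to Leake and Li (2026). They proved that a Gaussian target is extremal for the uniform random scan over disjoint blocks, also after some coordinates have been integrated out. To our knowledge, the extremal problem has remained open for general overlapping blocks and for deterministic orders.

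Overlapping blocks are also the subject of a conjecture of Caputo. It states that a block shuffle on any weighted hypergraph has the same spectral gap as the motion of one card (Bristiel and Caputo, 2024, Conjecture 1.7). For graphs, this is the conjecture of Aldous, proved by Caputo, Liggett and Richthammer (2010). Bristiel and Caputo (2024) treated weights that depend only on the size of the block. Alon, Kozma and Puder (2025) treated, among other cases, blocks consisting of a common set and at most two further points. Alon and Puder (2026) formulated a counterpart on the unitary group. Caputo, Quattropani and Sau (2026) proved the part of it that concerns the associated energy exchange process, and showed that on segment-like hypergraphs this process has the one-particle gap. Their results do not cover the walk on the group itself.

In this article, we solve the extremal problem for all blockings and all update orders. The main step is an inequality of Dobrushin type, in which oscillations are replaced by $L^2$ distances to subspaces and influences by maximal correlations. The matrices in this inequality turn out to be exactly those of the Gaussian sampler. As a consequence, we prove both conjectures above for all segment-like hypergraphs. For intervals, the conclusion is stronger than conjectured, since it holds for every update order. We do not settle the two conjectures for general hypergraphs.

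Section 2 formulates the extremal problem in terms of projections. Section 3 gives its solution and some explicit rates. Section 4 treats random walks on groups, and Section 5 discusses what remains open. All proofs are in the Supplementary Material that follows the references.

## 2 Blocked Gibbs samplers via orthogonal projections

Let $X=(X_1,\dots,X_d)$ have law $\pi$ on a product of standard Borel spaces, and write $[d]=\{1,\dots,d\}$. Redrawing coordinate $j$ acts on $L^2(\pi)$ as the orthogonal projection
$$P_jf=\mathbb E[f\mid X_i,\ i\neq j].$$

Only the Hilbert space structure will matter. Accordingly, let $P_1,\dots,P_d$ be any orthogonal projections on a real or complex Hilbert space $\mathcal H$. For nonempty $J\subseteq[d]$, let $P_J$ be the orthogonal projection onto $\bigcap_{j\in J}\operatorname{ran}P_j$, and put $\Pi=P_{[d]}$.

When we speak of a target $\pi$, we assume that $P_Jf=\mathbb E[f\mid X_i,\ i\notin J]$ for every $J$. Then $P_J$ redraws the block $J$, and $\Pi f=\mathbb Ef$. By Fubini's theorem, the assumption holds whenever $\pi$ has a positive density with respect to a product measure. On a finite space, it says that single-coordinate moves remain irreducible after any set of coordinates has been fixed.

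Throughout, $C=(c_{ij})$ is a symmetric $d\times d$ matrix with nonnegative entries and zero diagonal. Its largest eigenvalue is denoted by $\kappa$.

**Definition 1.** The projections $P_1,\dots,P_d$ are *$C$-admissible* if
$$\|P_iP_j-P_{\{i,j\}}\|\le c_{ij}\qquad\text{for all } i\ne j.$$

The projections of a target are $C$-admissible if, almost surely, the maximal correlation of $X_i$ and $X_j$ given the other coordinates is at most $c_{ij}$.

**Definition 2.** A *schedule* is a finitely supported probability distribution $s$ on finite sequences $(J_1,\dots,J_m)$ of nonempty subsets of $[d]$. Its operator is
$$T_s=\sum_{(J_1,\dots,J_m)}s(J_1,\dots,J_m)\,P_{J_1}\cdots P_{J_m}.\tag{1}$$

A random scan uses sequences of length one, and a deterministic scan uses a single sequence. The successive blocks of a sequence may depend on each other in any way. Collapsed samplers are included, since integrating out a set $U$ of coordinates amounts to adding $U$ to every block. Products and adjoints of operators of the form (1) are again of that form.

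We measure convergence by the norm $\|T_s-\Pi\|$ and by the asymptotic rate $r(T_s-\Pi)$, where $r(Y)=\lim_k\|Y^k\|^{1/k}$. The extremal problem is to find the largest values of these two quantities over all $C$-admissible targets.

We now describe the candidate for the worst case. Suppose that $\kappa<1$, so that $A=I-C$ is positive definite. Equip $\mathbb R^d$ with the inner product
$$\langle x,y\rangle_*=x^\top A^{-1}y,$$
and write $\|\cdot\|_*$ for the associated vector and operator norms. Let $E_J$ be the matrix with columns $e_j$, $j\in J$, and let $A_{JJ}=E_J^\top AE_J$. Define
$$M_J=I-AE_JA_{JJ}^{-1}E_J^\top.\tag{2}$$
The transpose of $M_J$ is the block Gauss–Seidel matrix of $A$. Let $M_s$ be the matrix obtained from (1) by replacing each $P_J$ with $M_J$. Under the Gaussian target $\mathrm N(0,A^{-1})$, this matrix describes the action of $T_s$ on linear functions.

## 3 Gaussian comparison for arbitrary schedules

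For $f\in\mathcal H$, define the vector $\delta(f)\in[0,\infty)^d$ by
$$\delta_j(f)=\|f-P_jf\|.$$
For a target $\pi$, the number $\delta_j(f)^2$ is the expected conditional variance of $f$ in coordinate $j$. Inequalities between vectors or matrices are understood entrywise.

The comparison rests on two propositions, proved in Section SM.2. The first controls the effect of one block update on $\delta(f)$.

**Proposition 1.** *Let $P_1,\dots,P_d$ be $C$-admissible, with $\kappa<1$. For every nonempty $J\subseteq[d]$, the matrix $M_J$ has nonnegative entries, and*
$$\delta(P_Jf)\le M_J\,\delta(f)\qquad\text{for all } f\in\mathcal H.$$

The second shows that $\delta(f)$ controls the distance to equilibrium. A sharper inequality of this kind is due to Kassabov (2011). The version below is enough for us and follows directly from Proposition 1.

**Proposition 2.** *Under the same assumptions, $\|f-\Pi f\|\le \mathbf 1^\top A^{-1}\delta(f)$ for all $f\in\mathcal H$.*

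Together, they give our main result.

**Theorem 1.** *Let $P_1,\dots,P_d$ be $C$-admissible, with $\kappa<1$. For every schedule $s$,*
$$\|T_s-\Pi\|\le\|M_s\|_*\qquad\text{and}\qquad r(T_s-\Pi)\le r(M_s).\tag{3}$$
*The Gaussian target $\mathrm N(0,(I-C)^{-1})$ is $C$-admissible, and it attains equality in both bounds for every schedule.*

The first bound has no multiplicative constant, although Proposition 2 carries one. Applied to $k$ repetitions of $s$, it gives $\|T_s^k-\Pi\|\le\|M_s^k\|_*$ for every $k\geq1$.

The sampler of Leake and Li (2026) corresponds to the uniform distribution on the blocks $J_1\cup U,\dots,J_m\cup U$, where $J_1,\dots,J_m,U$ partition $[d]$. Theorem 1 removes the restrictions on the blocks, on their probabilities and on their order.

The condition $\kappa<1$ cannot be relaxed.

**Proposition 3.** *Let $C$ be irreducible with $\kappa\ge1$, and let $s$ be a schedule that never uses the block $[d]$. Then the supremum of $r(T_s-\Pi)$ over $C$-admissible Gaussian targets is $1$.*

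Since $r(T_s-\Pi)\le\|T_s-\Pi\|\le1$, no nontrivial bound is possible in this case.

### 3.1 Dimension-free rates

The matrices in (3) can be bounded in terms of $\kappa$ alone.

**Proposition 4.** *Let $P_1,\dots,P_d$ be $C$-admissible, with $\kappa<1$.*

*(a) If $J_1\cup\dots\cup J_m=[d]$, then $\|P_{J_1}\cdots P_{J_m}-\Pi\|\le\kappa$.*

*(b) For all weights $w_J\ge0$ and all $f\in\mathcal H$,*
$$\sum_Jw_J\|f-P_Jf\|^2\ \ge\ (1-\kappa)\Big(\min_i\sum_{J\ni i}w_J\Big)\|f-\Pi f\|^2.$$

*(c) Suppose that $[d]$ is the disjoint union of nonempty sets $J$ and $J'$, and that $C$ vanishes on $J\times J$ and on $J'\times J'$. Then every alternating product of $\ell\ge2$ factors $M_J$ and $M_{J'}$ has $\|\cdot\|_*$-norm $\kappa^{\ell-1}$.*

By (a), any sweep that visits every coordinate contracts by the factor $\kappa$, whatever its order and whatever the dimension. By (c), this factor cannot be improved in general.

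For example, let $V_1\subset\dots\subset V_d$ be a uniformly random complete flag in $\mathbb F_q^{d+1}$, a target also considered by Leake and Li (2026). Nonadjacent subspaces are conditionally independent given the rest. Two adjacent subspaces form an incident point and line of a projective plane, and their maximal correlation is $\sqrt q/(q+1)$. Every sweep therefore contracts by a factor smaller than $2\sqrt q/(q+1)<1$. The total variation influence between adjacent subspaces is $q/(q+1)$, so the classical Dobrushin condition fails for large $d$.

## 4 Interval shuffles on compact groups

Let $n\ge2$, and let $\Gamma$ be one of the groups $S_n$, $SO(n)$ and $U(n)$, with $S_n$ viewed as the group of permutation matrices. For $B\subseteq[n]$, let $\Gamma_B$ be the subgroup fixing every basis vector $e_x$ with $x\notin B$. Shuffling the block $B$ acts on $L^2(\Gamma)$ by
$$R_Bf(g)=\int_{\Gamma_B}f(hg)\,dh,$$
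where $dh$ is the Haar probability measure. Here $\Pi=R_{[n]}$ is the projection onto constants.

The corresponding one-particle operator $K_B$ acts on $\mathbb R^n$. It replaces the entries indexed by $B$ with their mean. For a schedule $s$ of subsets of $[n]$, define $R_s$ and $K_s$ as in (1). The results of this section are proved in Section SM.3.

**Theorem 2.** *Suppose that every block used by $s$ is an interval with at least two points. Then*
$$\|R_s-\Pi\|=\big\|K_s|_{\mathbf 1^\perp}\big\|\qquad\text{and}\qquad r(R_s-\Pi)=r\big(K_s|_{\mathbf 1^\perp}\big).$$

As an illustration, consider the brickwork circuit whose layers alternately shuffle the pairs $\{1,2\},\{3,4\},\dots$ and the pairs $\{2,3\},\{4,5\},\dots$. The proof of Theorem 2 uses the matrix $C$ equal to half the adjacency matrix of a path with $n-1$ vertices, for which $\kappa=\cos(\pi/n)$. For $n\ge3$ and $\ell\ge2$ layers, Proposition 4(c) then gives
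$$\|R_s-\Pi\|=\cos^{\ell-1}(\pi/n)$$
on each of the three groups.

We now turn to spectral gaps. Given weights $w_B\ge0$, let $\operatorname{gap}_\Gamma(w)$ be the bottom of the spectrum of $\sum_Bw_B(I-R_B)$ on mean-zero functions. Let $\lambda(w)$ be the smallest eigenvalue of $\sum_Bw_B(I-K_B)$ on $\mathbf 1^\perp$. The following terminology is adapted from Caputo, Quattropani and Sau (2026).

**Definition 3.** The weights $w$ are *segment-like* if $[n]$ has an ordered partition $N_1,\dots,N_m$, with $m\ge2$, such that every block of positive weight is either contained in one part or is a union of consecutive parts.

Taking singletons as parts gives all weighted interval hypergraphs. The blocks inside a part are unrestricted.

**Proposition 5.** *If $w$ is segment-like, then*
$$\operatorname{gap}_{S_n}(w)=\operatorname{gap}_{SO(n)}(w)=\operatorname{gap}_{U(n)}(w)=\lambda(w).$$

For $S_n$, this is Caputo's conjecture for these weights. For $U(n)$, the conjecture of Alon and Puder predicts that the gap equals that of the two-particle Kipnis–Marchioro–Presutti process. The latter is the gap on polynomials of degree at most two in the energies $|g_{x1}|^2$ (Caputo, Quattropani and Sau, 2026), so it lies between $\operatorname{gap}_{U(n)}(w)$ and $\lambda(w)$. Proposition 5 therefore proves this conjecture for segment-like weights as well.

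The same reasoning applies to reflection groups. Let $W$ be a finite Coxeter group with $d$ simple reflections. For $J\subseteq[d]$, let $P_J$ be the average over the standard parabolic subgroup $W_J$, acting on $L^2(W)$.

**Proposition 6.** *For every schedule $s$, the norm and the spectral radius of $T_s-\Pi$ equal those of the same combination of averages in the reflection representation of $W$.*

The uniform schedule on singletons recovers the spectral gap found by Kassabov (2011).

## 5 Conclusion

We have shown that, among targets whose pairwise conditional correlations are bounded by $C$ with $\kappa<1$, a single Gaussian distribution is the slowest for every Gibbs schedule. For interval shuffles, the matrices of this Gaussian sampler already describe the motion of one particle, and the comparison becomes an identity.

Two limitations should be noted. First, our estimates are in $L^2$, and we do not know whether they have an analogue for relative entropy. Second, Theorem 2 does not extend to arbitrary blocks. On four points, the sequence $\{1,2\},\{3,4\},\{2,3\},\{1,4\}$ mixes one card exactly, but it produces at most $16$ of the $24$ permutations. A proof of Caputo's conjecture for general hypergraphs must therefore use a property of random scans that other schedules lack.

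---

# Supplementary Material

## SM.1 Notation and standard facts

We write $x_J=E_J^\top x$ and $M_j=M_{\{j\}}$. The adjoint of a matrix $M$ with respect to $\langle\cdot,\cdot\rangle_*$ is $M^\dagger$. We use three standard facts.

**(F1)** If $S$ is the average of finitely many orthogonal projections, then $S^k$ converges strongly to the projection onto the intersection of their ranges. Indeed, $0\le S\le I$ as an operator, and the fixed space of $S$ is that intersection. The claim follows from the spectral theorem.

**(F2)** If $Y$ is self-adjoint, then $r(Y)=\|Y\|$.

**(F3)** Let $G$ be a matrix with nonnegative entries, and let $v$ be a vector with positive entries. If $Gv\le av$, then $r(G)\le a$. If $Gv\ge av$, then $r(G)\ge a$.

## SM.2 Proofs of Section 3

Iterating an entrywise vector inequality is the method of Dobrushin (1970). Passing from a contraction estimate to a spectral bound is also classical (Chen, 1998). The specific ingredient here is inequality (SM.2), whose coefficients coincide with those of the Gaussian sampler.

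**Proof of Proposition 1.** We first treat $J=\{j\}$. Since $A_{jj}=1$, formula (2) gives
$$(M_jx)_j=0,\qquad (M_jx)_i=x_i+c_{ij}x_j\quad(i\ne j).\tag{SM.1}$$
Thus $M_j$ has nonnegative entries. As $\delta_j(P_jf)=0$, it remains to prove that, for $i\neq j$,
$$\delta_i(P_jf)\le\delta_i(f)+c_{ij}\,\delta_j(f).\tag{SM.2}$$

Put
$$c=c_{ij},\qquad g=P_jf-P_{\{i,j\}}f,\qquad u=(I-P_i)P_jf=(I-P_i)g.$$
We may assume that $u\ne0$. Since $P_jg=g$ and $P_{\{i,j\}}g=0$, admissibility gives $\|P_ig\|\le c\|g\|$. Hence
$$\|u\|^2\ge(1-c^2)\|g\|^2.$$
On the other hand,
$$\|u\|^2=\langle u,g\rangle=\langle P_ju,g\rangle\le\|P_ju\|\,\|g\|.$$
These two inequalities give
$$\|P_ju\|^2\ge\frac{\|u\|^4}{\|g\|^2}\ge(1-c^2)\|u\|^2,$$
that is, $\|(I-P_j)u\|\le c\|u\|$. Since $u=(I-P_i)u$, we obtain
$$\|u\|^2=\langle u,P_jf\rangle=\langle u,(I-P_i)f\rangle-\langle(I-P_j)u,(I-P_j)f\rangle\le\|u\|\big(\delta_i(f)+c\,\delta_j(f)\big).$$
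Dividing by $\|u\|=\delta_i(P_jf)$ proves (SM.2).

Now let $J$ be arbitrary. By (2), we have $(M_Jx)_J=0$. Moreover, $x-M_Jx$ lies in the column space of $AE_J$, which is $\langle\cdot,\cdot\rangle_*$-orthogonal to $\{y:y_J=0\}$. Therefore
$$M_J\ \text{is the }\langle\cdot,\cdot\rangle_*\text{-orthogonal projection onto }\{x:x_J=0\}.\tag{SM.3}$$
In particular, $\operatorname{ran}M_J=\bigcap_{j\in J}\operatorname{ran}M_j$.

Let $S=|J|^{-1}\sum_{j\in J}P_j$ and $N=|J|^{-1}\sum_{j\in J}M_j$. Each $\delta_i$ is a seminorm, so the singleton case gives $\delta(Sf)\le N\delta(f)$. Since $N$ has nonnegative entries, this can be iterated:
$$\delta(S^kf)\le N^k\delta(f)\qquad(k\ge0).\tag{SM.4}$$
Apply (F1) in $\mathcal H$ and in $(\mathbb R^d,\langle\cdot,\cdot\rangle_*)$. It gives $S^kf\to P_Jf$ and $N^k\to M_J$. Hence $M_J$ has nonnegative entries, and the limit of (SM.4) is the required inequality. ∎

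**Proof of Proposition 2.** Take $J=[d]$ in (SM.4). Then $N=I-A/d$. The matrix $A$ is positive definite with trace $d$, so $r(N)<1$ and $\sum_{k\ge0}N^k=dA^{-1}$.

For every $h\in\mathcal H$, the triangle inequality gives $\|h-Sh\|\le d^{-1}\mathbf 1^\top\delta(h)$. Since $S^kf\to\Pi f$,
$$\|f-\Pi f\|\le\sum_{k\ge0}\|S^kf-S^{k+1}f\|\le\frac1d\sum_{k\ge0}\mathbf 1^\top N^k\delta(f)=\mathbf 1^\top A^{-1}\delta(f).\qquad∎$$

**Proof of Theorem 1.** We begin with the asymptotic rate. Apply Proposition 1 successively to the factors of each product in (1), and then use the triangle inequality. This gives
$$\delta(T_sf)\le M_s\,\delta(f).$$
The matrices $M_s$ and $A^{-1}=\sum_{k\ge0}C^k$ have nonnegative entries, and $\delta(f)\le\|f\|\mathbf 1$. Also $T_s\Pi=\Pi T_s=\Pi$. Proposition 2 therefore yields, for $k\geq1$,
$$\|(T_s-\Pi)^kf\|=\|T_s^kf-\Pi T_s^kf\|\le\big(\mathbf 1^\top A^{-1}M_s^k\mathbf 1\big)\|f\|.$$
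Taking the supremum over unit vectors, then $k$th roots, and letting $k\to\infty$, we obtain $r(T_s-\Pi)\le r(M_s)$.

Next we bound the norm. Let $s'$ be the schedule obtained by drawing two independent sequences from $s$, reversing the first, and concatenating them. The $P_J$ are self-adjoint in $\mathcal H$, and the $M_J$ are self-adjoint for $\langle\cdot,\cdot\rangle_*$ by (SM.3). Hence
$$T_{s'}=T_s^*T_s,\qquad M_{s'}=M_s^\dagger M_s.$$
By (F2) and the first part of the proof applied to $s'$,
$$\|T_s-\Pi\|^2=r(T_{s'}-\Pi)\le r(M_{s'})=\|M_s\|_*^2.$$

Finally, let $X\sim\mathrm N(0,A^{-1})$. Given the other coordinates, $(X_i,X_j)$ is Gaussian with precision
$$\begin{pmatrix}1&-c_{ij}\\-c_{ij}&1\end{pmatrix},$$
so its correlation is $c_{ij}$. The maximal correlation of a Gaussian pair is the absolute value of its correlation (Gebelein, 1941). This target is therefore $C$-admissible.

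The map $x\mapsto f_x=x^\top X$ is an isometry from $(\mathbb R^d,\langle\cdot,\cdot\rangle_*)$ into the mean-zero functions. The formula for Gaussian conditional means reads
$$\mathbb E[X\mid X_i,\ i\notin J]=X-E_JA_{JJ}^{-1}E_J^\top AX=M_J^\top X.$$
Thus $P_Jf_x=f_{M_Jx}$, and so $T_sf_x=f_{M_sx}$. This gives the reverse of both inequalities in (3). ∎

**Proof of Proposition 3.** For $0<t<1/\kappa$, consider the centered Gaussian target with precision $A_t=I-tC$. It is $C$-admissible because $t<1$. Let $M_{J,t}$ and $M_{s,t}$ be the associated matrices.

Let $v$ be a positive Perron eigenvector of $C$. Then
$$M_{J,t}^\top v=v-(1-t\kappa)\,E_J\,(I-tC_{JJ})^{-1}v_J.$$
For $J\ne[d]$, irreducibility implies $r(C_{JJ})<\kappa$. The inverse above therefore stays bounded as $t\uparrow1/\kappa$, and so does $M_{J,t}$. It follows that $M_{J,t}^\top v\to v$ for every block used by $s$, and hence $M_{s,t}^\top v\to v$.

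By (F3), $\liminf r(M_{s,t})\ge1$. The equality case of Theorem 1 completes the proof. ∎

**Proof of Proposition 4.** Fix $a\in(\kappa,1)$, and put $v=\sum_{k\ge0}(C/a)^k\mathbf 1$. Then $v$ has positive entries and $Cv\le av$, so $Av\ge(1-a)v$.

Let $G_J=M_J^\top$. This matrix has nonnegative entries and leaves the coordinates outside $J$ unchanged. Since $A_{JJ}^{-1}=\sum_{k\ge0}C_{JJ}^k\ge I$ entrywise,
$$(G_Jv)_J=v_J-A_{JJ}^{-1}(Av)_J\le a\,v_J.\tag{SM.5}$$

(a) Apply to $v$ a sequence of matrices $G_J$ whose blocks cover $[d]$. By (SM.5), every intermediate vector lies between $0$ and $v$. Once coordinate $i$ has been visited, it remains at most $av_i$. The product therefore maps $v$ to a vector that is at most $av$.

Let $T=P_{J_1}\cdots P_{J_m}$. The operator $T^*T$ corresponds to two successive covering sequences, so the transpose of its matrix maps $v$ to a vector that is at most $a^2v$. By (F2), (F3) and Theorem 1,
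$$\|T-\Pi\|^2=r(T^*T-\Pi)\le a^2.$$
Now let $a\downarrow\kappa$.

(b) We may assume that $\sum_Jw_J=1$. Let $s$ be the corresponding random scan, and put $\theta=\min_i\sum_{J\ni i}w_J$. By (SM.5),
$$M_s^\top v\le\big(1-(1-a)\theta\big)v.$$
The operator $T_s$ is self-adjoint. Hence (F2), (F3) and Theorem 1 give $\|T_s-\Pi\|\le1-(1-a)\theta$. The left side of (b) equals $\langle f,(I-T_s)f\rangle$, and the claim follows as $a\downarrow\kappa$.

(c) Let $D$ be the $J\times J'$ submatrix of $C$. Its largest singular value is $\kappa$. Since $A_{JJ}$ and $A_{J'J'}$ are identity matrices,
$$(M_Jx)_{J'}=x_{J'}+D^\top x_J,\qquad (M_{J'}x)_J=x_J+Dx_{J'}.$$
Thus $M_JM_{J'}M_J$ acts on $\operatorname{ran}M_J=\{x:x_J=0\}$ as $D^\top D$, and its spectral radius is $\kappa^2$.

If $Y$ is an alternating product of $\ell$ factors ending in $M_J$, then $Y^\dagger Y=(M_JM_{J'}M_J)^{\ell-1}$. Hence $\|Y\|_*=\kappa^{\ell-1}$. The other case is symmetric. ∎

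## SM.3 Proofs of Section 4

For $S_n$, Step 2 below is related to the monotonicity used by Wilson (2004) for adjacent transpositions. Our argument needs no order on the state space, which allows us to treat the three groups together.

**Proof of Theorem 2.** Put $d=n-1$ and $P_j=R_{\{j,j+1\}}$. For an interval $B=\{a,\dots,b\}$ with $a<b$, let $J(B)=\{a,\dots,b-1\}$.

The subgroups $\Gamma_{\{j,j+1\}}$, $j\in J(B)$, generate $\Gamma_B$. For $S_n$ this is generation by adjacent transpositions, and for $SO(n)$ and $U(n)$ it is elimination by Givens rotations. Consequently $R_B=P_{J(B)}$.

*Step 1: admissibility.* We show that the $P_j$ are $C$-admissible, where $c_{ij}=1/2$ if $|i-j|=1$ and $c_{ij}=0$ otherwise. If $|i-j|\ge2$, the two subgroups commute, and $P_iP_j=P_{\{i,j\}}$.

For adjacent indices, the operators $P_j$, $P_{j+1}$ and $P_{\{j,j+1\}}$ act separately on each coset $\Gamma_{\{j,j+1,j+2\}}g$. It therefore suffices to take $n=3$. In that case, $\operatorname{ran}P_1$ consists of the functions of the third row of $g$, and $\operatorname{ran}P_2$ of the functions of the first row.

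Each row is uniform on a set $\mathcal S$. This set is $\{e_1,e_2,e_3\}$ for $S_3$, the unit sphere of $\mathbb R^3$ for $SO(3)$, and the unit sphere of $\mathbb C^3$ for $U(3)$. Given one row $u$, the other is uniform on $\mathcal S\cap u^\perp$. Hence $\|P_1P_2-\Pi\|$ is the norm, on mean-zero functions in $L^2(\mathcal S)$, of the operator
$$\mathcal F\psi(u)=\text{mean of }\psi\text{ over }\mathcal S\cap u^\perp.$$
We compute this norm in the three cases.

1. For $S_3$, every mean-zero $\psi$ satisfies $\mathcal F\psi=-\psi/2$.

2. For $SO(3)$, the operator $\mathcal F$ commutes with rotations. It therefore acts as a scalar on the spherical harmonics of each degree $k$. Take $\psi(v)=(v_1+\mathrm iv_2)^k$ and $u=e_1$, so that $\psi(u)=1$. The scalar is
$$\frac{\mathrm i^k}{2\pi}\int_0^{2\pi}\cos^k\vartheta\,d\vartheta.$$
It vanishes for odd $k$, and has modulus at most $1/2$ for even $k\ge2$.

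3. For $U(3)$, the space $L^2(\mathcal S)$ is the orthogonal sum of the spaces of harmonic polynomials of bidegree $(p,q)$. These are irreducible and pairwise inequivalent (Rudin, 1980, Chapter 12), so $\mathcal F$ acts as a scalar on each. Take $\psi(v)=v_1^p\bar v_2^{\,q}$. If $p\ne q$, the scalar is zero, because $\mathcal S\cap u^\perp$ is invariant under multiplication by phases. If $p=q$, take $u=(1,1,0)/\sqrt2$, so that $\psi(u)=2^{-p}$. A uniform point of $\mathcal S\cap u^\perp$ has the form $(z/\sqrt2,-z/\sqrt2,z')$, with $|z|^2$ uniform on $[0,1]$. The scalar is therefore $(-1)^p/(p+1)$, which has modulus at most $1/2$ for $p\ge1$.

This proves admissibility. The largest eigenvalue of $C$ is $\cos(\pi/n)<1$.

*Step 2: the upper bounds.* Let $\nabla$ be the $(n-1)\times n$ matrix defined by $(\nabla\varphi)_j=\varphi_j-\varphi_{j+1}$. Its kernel consists of the constant vectors, and $\nabla\nabla^\top=2A$. Thus $\nabla$ is a bijection from $\mathbf 1^\perp$ onto $\mathbb R^{n-1}$, and
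$$\|\nabla\varphi\|_*^2=2\,\varphi^\top\nabla^\top(\nabla\nabla^\top)^{-1}\nabla\varphi=2\|\varphi\|^2\qquad(\varphi\perp\mathbf 1).$$

For an interval $B$, the operator $K_B$ is the orthogonal projection onto the vectors that are constant on $B$. These are the vectors with $(\nabla\varphi)_{J(B)}=0$. By (SM.3), it follows that $\nabla K_B=M_{J(B)}\nabla$ on $\mathbf 1^\perp$.

Hence $K_s|_{\mathbf 1^\perp}$ is isometrically equivalent to the matrix in Theorem 1. That theorem gives both upper bounds.

*Step 3: the lower bounds.* Put $\eta_x(g)=|g_{x1}|^2$ and $F_\varphi=\sum_x\varphi_x\eta_x$. Averaging over $\Gamma_B$ replaces each $\eta_x$, $x\in B$, by the mean of these variables, and leaves the others unchanged. Thus $R_BF_\varphi=F_{K_B\varphi}$.

Under Haar measure, the variables $\eta_x$ are exchangeable and are not almost surely equal. For $\varphi\perp\mathbf 1$, it follows that
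$$\mathbb EF_\varphi=0,\qquad \mathbb EF_\varphi^2=\big(\mathbb E\eta_1^2-\mathbb E\eta_1\eta_2\big)\|\varphi\|^2,$$
and the constant in parentheses is positive. Therefore $R_s-\Pi$ has an invariant subspace on which it is isometrically equivalent to $K_s|_{\mathbf 1^\perp}$. This gives both lower bounds. ∎

**Proof of Proposition 5.** Let $\widetilde w$ be obtained from $w$ by discarding the blocks contained in a single part. After relabelling $[n]$, the remaining blocks are intervals with at least two points.

Theorem 2, applied to the random scan with probabilities proportional to $\widetilde w$, gives $\operatorname{gap}_\Gamma(\widetilde w)=\lambda(\widetilde w)$. This identity is trivial if $\widetilde w=0$. Adding blocks cannot decrease the gap, and Step 3 above applies to arbitrary blocks. Hence
$$\lambda(\widetilde w)=\operatorname{gap}_\Gamma(\widetilde w)\le\operatorname{gap}_\Gamma(w)\le\lambda(w).$$

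It remains to show that $\lambda(w)\le\lambda(\widetilde w)$. The operator $\widetilde L=\sum_B\widetilde w_B(I-K_B)$ preserves the space $V_0$ of vectors that are constant on each part. The orthogonal complement of $V_0$ is the sum, over $k$, of the zero-sum vectors supported on $N_k$. On the $k$th summand, $\widetilde L$ acts as the scalar $D_k=\sum_{B\supseteq N_k}\widetilde w_B$.

The centered indicator of $N_k$ is a nonzero vector in $V_0\cap\mathbf 1^\perp$. Its Rayleigh quotient is
$$\sum_{B\supseteq N_k}\widetilde w_B\,\frac{1-|N_k|/|B|}{1-|N_k|/n}\le D_k.$$
Thus $\lambda(\widetilde w)$ is attained by a vector in $V_0\cap\mathbf 1^\perp$. Every discarded block fixes this vector, so $\lambda(w)\le\lambda(\widetilde w)$. ∎

**Proof of Proposition 6.** Let $m_{ij}$ be the order of the product of the $i$th and $j$th simple reflections, and put $c_{ij}=\cos(\pi/m_{ij})$ for $i\ne j$.

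Decompose $L^2(W)$ into irreducible representations of the dihedral group $W_{\{i,j\}}$. On each one-dimensional representation, $P_iP_j-P_{\{i,j\}}$ vanishes. On each two-dimensional one, $P_i$ and $P_j$ project onto lines meeting at an angle $k\pi/m_{ij}$, with $1\le k<m_{ij}/2$. The projections are therefore $C$-admissible.

The matrix $A=I-C$ is the Gram matrix of the unit simple roots $\beta_1,\dots,\beta_d$, so it is positive definite. The map $\varphi\mapsto(\langle\beta_j,\varphi\rangle)_{j}$ is an isometry from the reflection representation onto $(\mathbb R^d,\langle\cdot,\cdot\rangle_*)$. It sends the vectors fixed by $W_J$ onto $\{x:x_J=0\}$. By (SM.3), it identifies the average over $W_J$ with $M_J$.

Theorem 1 now gives the upper bounds. The lower bounds hold because the reflection representation occurs in $L^2(W)$ and is orthogonal to the constants. ∎
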